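\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Injective envelopes of separable operator systems]{On the classification of injective envelopes of separable operator systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the injective envelopes of separable operator systems up to isomorphism. Each of them is the injective envelope of an AF algebra, and exactly one of them is a factor not of type I. In particular, all separable simple infinite dimensional unital $C^*$-algebras, nuclear or not, have the same injective envelope. We obtain the same classification for regular monotone completions. We also prove Ozawa's conjecture for antiliminal and for prime $C^*$-algebras: a separable exact algebra of either kind is contained in a nuclear $C^*$-subalgebra of its injective envelope.
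\end{abstract}

\maketitle

\section{Introduction}

By the work of Gleason \cite{G}, a commutative $C^*$-algebra $C(X)$ has a smallest injective extension. For metrizable $X$, this extension is determined by the number of isolated points of $X$ and by whether they are dense. In the noncommutative setting, Choi and Effros proved that an injective operator system carries a $C^*$-algebra product \cite{CE}, and Hamana constructed the injective envelope $I(\cl S)$ of every operator system $\cl S$ \cite{H1,H2}. For a $C^*$-algebra $A$, he also constructed the regular monotone completion $\ov A$, which lies between $A$ and $I(A)$ \cite{H3}.

The injective envelope is built into the tensor theory of operator systems \cite{KPTT1,KPTT2,AKRS}. The tensor product $\rm el$ is defined by the inclusion $\cl S\otimes\cl T\subset I(\cl S)\otimes_{\max}\cl T$. Answering a question in \cite{KPTT2}, Han proved that $\cl S$ has the weak expectation property (WEP) precisely when this inclusion induces the maximal tensor product for every $\cl T$ \cite{Han}. It is natural to ask what the algebra $I(\cl S)$ is, and how much of $\cl S$ it remembers.

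Earlier work determined the type. If $A$ is separable, simple, unital and infinite dimensional, then $\ov A$ and $I(A)$ are type III $AW^*$-factors which are not von Neumann algebras \cite{W,H1,H3}. Summands of type II never occur for separable $A$ \cite{OS,AF}. Up to completely bounded linear isomorphism, there are only two infinite dimensional injective operator systems on a separable Hilbert space \cite{RW}. These results do not decide whether the $C^*$-algebra $I(A)$ depends on $A$, and to our knowledge this has remained open. There are $2^{\mathfrak c}$ small monotone complete factors of type III \cite{SW}, so the type alone says little.

In this paper, we give a complete classification in the separable case. In section 3, we characterize $\ov A$ by a norm condition on positive elements, which can be arranged in countably many steps.

In section 4, we prove that the injective envelope of a separable operator system is a product of algebras
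$$I(F)\quad\text{and}\quad I(C(\Delta)\otimes F),\qquad F=M_1,M_2,\dots,\ \cl K+\bb C1,\ M_{2^\infty},$$
where $\Delta$ is the Cantor set and $\cl K$ is the algebra of compact operators. The multiplicities form a complete invariant (Theorem \ref{main}). In particular, every separable prime antiliminal $C^*$-algebra has the same injective envelope as the CAR algebra $M_{2^\infty}$. For instance,
$$I(M_{2^\infty})\cong I(\cl O_2)\cong I(C^*_r(\bb F_2))\cong I(C^*(\bb F_2)).$$
Thus nuclearity, exactness and the WEP depend on the position of $\cl S$ in $I(\cl S)$ and cannot be read from the algebra $I(\cl S)$. The result is an analogue of Connes' uniqueness theorem for the injective ${\rm II}_1$ factor \cite{Co}. It is also a noncommutative counterpart of the theorem of Sullivan, Weiss and Wright that actions of countable groups are generically hyperfinite \cite{SWW}.

Ozawa conjectured that for every separable exact $C^*$-algebra $A$ there is a nuclear $C^*$-algebra $N$ with $A\subset N\subset I(A)$, and he proved this for reduced free group algebras \cite{O}. Kalantar and Kennedy proved it for the reduced algebras of all exact discrete groups \cite{KK}. Rigid inclusions involving Kirchberg algebras were constructed by Suzuki \cite{Su}. In section 5, we prove the conjecture for all antiliminal algebras and all prime algebras (Theorem \ref{ozawa}). For an algebra which is both, one can take $N=\cl O_2$. We do not settle the conjecture for the remaining algebras.

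\section{Preliminaries}

Our $C^*$-algebras are unital and subalgebras contain the unit, with the exception of ideals and hereditary subalgebras. A nonunital algebra is to be replaced by its unitization. We put $\cl K^+=\cl K+\bb C1$, and we write $P(A)$ for the set of positive elements of norm one in $A$.

The injective envelope $I(\cl S)$ is an injective operator system containing $\cl S$ which is rigid: the identity is the only unital completely positive map on $I(\cl S)$ fixing $\cl S$. It is unique. It is also essential: a unital completely positive map on $I(\cl S)$ is a complete order embedding if its restriction to $\cl S$ is. It is a monotone complete $C^*$-algebra, and it contains $\cl S$ as a subalgebra when $\cl S$ is a $C^*$-algebra \cite{H1,H2}. If $\cl S\subset\cl T\subset I(\cl S)$, then $I(\cl T)=I(\cl S)$. In particular, $I(\cl S)=I(C^*_e(\cl S))$, where $C^*_e(\cl S)$ is the subalgebra generated by $\cl S$.

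For $C^*$-algebras $A\subset B\subset I(A)$, essentiality and rigidity give respectively:
\begin{enumerate}
\item[(E1)] every nonzero closed ideal of $B$ has nonzero intersection with $A$;
\item[(E2)] every element of $B$ commuting with $A$ is central in $B$.
\end{enumerate}
A unital completely positive map on a product which fixes the units of the factors acts coordinatewise. Hence rigidity also gives
\begin{equation}\label{product}
I\Big(\prod_kA_k\Big)=\prod_kI(A_k)=I\Big(\bb C1+\bigoplus_kA_k\Big).
\end{equation}

A subalgebra $A\subset B$ is order dense if each $x\in B_{sa}$ is the supremum of $\{a\in A_{sa}:a\le x\}$. The regular monotone completion $\ov A$ is a monotone complete $C^*$-algebra in which $A$ is order dense and which is the monotone closure of $A$. It exists, it is unique up to an isomorphism fixing $A$, and $A\subset\ov A\subset I(A)$ \cite[Theorem 3.1]{H3}.

In a monotone complete $C^*$-algebra, the maps $x\mapsto y^*xy$ preserve suprema of bounded increasing nets, and commutants of self-adjoint sets are monotone closed \cite{SW}. Such an algebra is an $AW^*$-algebra, and we freely use the comparison theory and the type decomposition of these algebras \cite{Be}. We write $c(p)$ for the central support of a projection $p$. An $AW^*$-algebra of type I is a product of homogeneous ones \cite{K}, and it is injective \cite{H3}.

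In a type III algebra with a faithful state, projections with the same central support are equivalent. Indeed, if $c(f)=c(e)$, then $f$ is a countable orthogonal sum of projections subequivalent to $e$, while $e$ is an infinite orthogonal sum of copies of itself. So $f\precsim e$, and the Schr\"oder--Bernstein theorem applies.

An element $a\in A_+$ is abelian if $aAa$ is commutative, and $A$ is antiliminal if it has no nonzero abelian element. A separable prime $C^*$-algebra has a faithful irreducible representation. The image contains no nonzero compact operator if the algebra is antiliminal, and it contains all compact operators otherwise \cite{Pe}.

Every pure state $\psi$ on $A$ can be excised \cite{AAP}: there is a net $(a_\lambda)$ in $P(A)$, decreasing to the support projection of $\psi$ in $A^{**}$, such that
$$\|a_\lambda xa_\lambda-\psi(x)a_\lambda^2\|\to0,\qquad x\in A.$$

\section{Peaking subalgebras}

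We first replace order density by a condition on norms. Related conditions appear in the filling families of Kirchberg and Sierakowski \cite{KS}.

\begin{defn}
A subset $\cl P$ of $P(B)$ {\sl peaks} in $B$ if for all $b\in P(B)$ and $\varepsilon>0$ there is $a\in\cl P$ with $\|ba-a\|<\varepsilon$. A subalgebra $A$ peaks in $B$ if $P(A)$ does.
\end{defn}

For contractions $a,b,c$, we have
\begin{equation}\label{trans}
\|ca-a\|\le\|cb-b\|+2\|ba-a\|.
\end{equation}
Thus, to prove that $A$ peaks in $B$, it suffices to consider $b$ in a set which peaks in $B$. In particular, the relation is transitive.

\begin{lem}\label{dense}
An order dense subalgebra $A\subset B$ peaks in $B$.
\end{lem}

\begin{proof}
Let $b\in P(B)$ and $\varepsilon>0$. The element $1-b$ is the infimum of its majorants in $A$, and it is not invertible. Hence there is $c\in A$ with $c\ge1-b$ whose spectrum meets $[0,\varepsilon^2)$. By functional calculus, we find $a\in P(A)$ with $\|aca\|<\varepsilon^2$. Then
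$$\|(1-b)a\|^2\le\|a(1-b)a\|<\varepsilon^2.$$
\end{proof}

\begin{lem}\label{separate}
Suppose that $A$ peaks in $B$. Let $r,c\in B$ be positive and invertible with $r\not\le c$. Then there is $d\in A_+$ such that $r-d$ is positive and invertible and $d\not\le c$.
\end{lem}

\begin{proof}
Since $c^{-1}\not\le r^{-1}$, there are a pure state $\psi$ on $B$ and $t>0$ with
$$t\psi(r^{-1})<1<t\psi(c^{-1}).$$
We excise $\psi$ by some $b\in P(B)$ and take $a\in P(A)$ with $\|ba-a\|$ small. In this way we can make $\|axa-\psi(x)a^2\|$ as small as we wish for $x=r^{-1}$ and $x=c^{-1}$. So we may assume that
$$t\|ar^{-1}a\|<1<t\|ac^{-1}a\|.$$
For $d=ta^2$, this reads $\|r^{-1/2}dr^{-1/2}\|<1<\|c^{-1/2}dc^{-1/2}\|$.
\end{proof}

\begin{thm}\label{criterion}
Let $A$ be a separable subalgebra of a monotone complete $C^*$-algebra $\cl M$. The following are equivalent:
\begin{enumerate}
\item[(i)] $A$ peaks in $\cl M$;
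\item[(ii)] every self-adjoint element of $\cl M$ is the supremum of an increasing sequence in $A_{sa}$;
\item[(iii)] $\cl M$ is the regular monotone completion of $A$.
\end{enumerate}
\end{thm}

\begin{proof}
By definition, (ii) implies (iii). By Lemma \ref{dense}, (iii) implies (i).

$\rm(i)\Rightarrow(ii).$ Adding a scalar, we may assume that the given element $r_0$ is positive and invertible. Let $(a_n)$ be a sequence in $P(A)$ each of whose tails is dense. We choose $d_n\in A_+$ and states $\omega_n$ on $\cl M$ so that $r_n=r_{n-1}-d_n$ is positive and invertible and
\begin{equation}\label{small}
\omega_n(r_n)+\omega_n(1-a_n)<1/n.
\end{equation}
Given $r_{n-1}$, take $0<\delta<1/n$ such that $r_{n-1}-\delta$ is positive and invertible, and put $c=r_{n-1}+(1-a_n)-\delta$. Since $1-a_n$ is not invertible, we have $r_{n-1}\not\le c$. Lemma \ref{separate} provides $d_n$, and any state with $\omega_n(d_n)>\omega_n(c)$ satisfies \eqref{small}.

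It remains to show that $r=\inf_nr_n$ is zero. Otherwise, put $b=r/\|r\|$. For infinitely many $n$, we have $\|ba_n-a_n\|<1/2$. For these $n$, the Cauchy--Schwarz inequality gives
$$\omega_n(b)\ge\omega_n(a_n)-\frac12-|\omega_n(b(1-a_n))|\ge\frac12-\frac1n-\frac1{\sqrt n}.$$
This contradicts $\omega_n(r)\le\omega_n(r_n)<1/n$.
\end{proof}

\begin{cor}\label{same}
If a separable subalgebra $A$ peaks in $B$, then $\ov B$ is the regular monotone completion of $A$. Hence $A\subset B\subset\ov A\subset I(A)$ and $I(A)=I(B)$.
\end{cor}

\begin{proof}
By Lemma \ref{dense} and transitivity, $A$ peaks in $\ov B$.
\end{proof}

\section{Classification of injective envelopes}

We now construct a peaking AF subalgebra of a standard form inside $\ov A$. Until the end of Proposition \ref{model}, $\cl M$ denotes a monotone complete $C^*$-algebra in which some countable set peaks, and $Z$ denotes its center. By Theorem \ref{criterion}, $\ov A$ is such an algebra when $A$ is separable.

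Taking spectral projections and using \eqref{trans}, we obtain a sequence $(q_j)$ of nonzero projections which peaks in $\cl M$. If $\omega_j$ is a state with $\omega_j(q_j)=1$, then $\sum_j2^{-j}\omega_j$ is faithful. So orthogonal families of nonzero projections are countable.

If $z$ is a central projection, $b\in P(z\cl M)$ and $\|bq_j-q_j\|<1$, then $q_j\le z$. It follows that every nonzero central summand of $\cl M$ again has a countable peaking set. It also follows that every nonzero central projection dominates some $c(q_j)$. We denote by $C$ the subalgebra of $Z$ generated by the projections $c(q_j)$.

For regular completions, the next fact is due to M. Ozawa and Sait\^o \cite{OS}. We include a short proof.

\begin{prop}\label{noII}
The algebra $\cl M$ has no summand of type $\rm II$.
\end{prop}

\begin{proof}
Otherwise, we may assume that $\cl M$ is of type II. Let $e$ be a finite projection with $c(e)=1$. By repeated halving, we find orthogonal projections $e_0,e_1,\ldots\le e$ with central support $1$. For $j\ge1$, choose a nonzero projection $p_j\le q_j$ with $p_j\precsim e_j$. Put $f_0=0$, $f_j=p_1\vee\dots\vee p_j$ and $p=\bigvee_jp_j$. The parallelogram law gives $f_j-f_{j-1}\precsim p_j$, and so $p\precsim e-e_0$. Since $e$ is finite, we have $p\ne1$. But $\|(1-p)q_j-q_j\|=\|pq_j\|=1$ for every $j$, which contradicts the choice of $(q_j)$.
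\end{proof}

The following lemma is the main step. Its use of excision to produce matrix units is reminiscent of Glimm's construction \cite{Gl}. Here, comparison theory lets us complete them to a unital system.

\begin{lem}\label{step}
Suppose that $\cl M$ is of type $\rm III$. Let $D\subset\cl M$ be a unital copy of $M_n$, $q$ a nonzero projection and $\varepsilon>0$. Then there are a unital copy $D_1\supset D$ of $M_{2^tn}$, for some $t\ge1$, and a nonzero projection $p\in C^*(C,D_1)$ such that $\|qp-p\|<\varepsilon$.
\end{lem}

\begin{proof}
We write $\cl M=M_n(\cl N)$, where $\cl N=D'\cap\cl M$ is of type III with center $Z$. Since $c(e_{11})=1$, there is a nonzero partial isometry $v$ with $vv^*\le q$ and $v^*v\le e_{11}$. We regard $v$ as a column with entries $v_1,\dots,v_n\in\cl N$. Then $e=\sum_iv_i^*v_i$ is a nonzero projection of $\cl N$.

Let $0<\delta<n^{-2}$. We cut $e$ down successively by spectral projections of the compressed real and imaginary parts of the elements $v_i^*v_j$, and we cut $v$ down accordingly. After that, there is a positive scalar matrix $\gamma$ of trace one with
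$$\|[v_i^*v_j]_{i,j}-\gamma\otimes e\|<\delta.$$
Replacing $q$ and $v$ by $UqU^*$ and $Uv$ for a unitary $U\in D$ does not affect the statement. So we may assume that $\gamma$ is diagonal with entries $\gamma_1\ge\dots\ge\gamma_n$.

Let $s\ge1$ be the number of indices with $\gamma_i>\sqrt\delta$. For $i>s$, we have $\|v_i\|^2\le\sqrt\delta+\delta$. The row $R=(\gamma_i^{-1/2}v_i)_{i\le s}$ satisfies $\|R^*R-I_s\otimes e\|\le\sqrt\delta$. We put
$$(w_1,\dots,w_s)=R(R^*R)^{-1/2},$$
the inverse being taken in $M_s(e\cl Ne)$. Then $w_i^*w_j=\delta_{ij}e$ and $\|\gamma_i^{1/2}w_i-v_i\|\le\sqrt\delta$. Let $y$ be the column with entries $\gamma_1^{1/2}w_1,\dots,\gamma_s^{1/2}w_s,0,\dots,0$. We have
$$\|y-v\|\le2n\delta^{1/4}.$$

Choose a nonzero projection $z\in C$ with $z\le c(e)$. By halving, choose a projection $f\le ez$ with $c(f)=c(ez-f)=z$. We replace $v,y,w_i$ by $vf,yf,w_if$. The last estimate is preserved, and now $z-\sum_{i\le s}w_iw_i^*$ has central support $z$.

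Take $m=2^t>s$ and split this projection into $m-s$ projections with central support $z$. Each of them is equivalent to $f$. Hence there are $w_{s+1},\dots,w_m\in\cl N$ such that
$$w_i^*w_j=\delta_{ij}f\quad(i,j\le m),\qquad\sum_{i=1}^mw_iw_i^*=z.$$
To the matrix units $w_iw_j^*$ we add any system of $m\times m$ matrix units in $\cl N$ with sum $1-z$. We obtain a unital copy of $M_m$ in $\cl N$. Let $D_1$ be the algebra generated by this copy and $D$.

Since $y^*y$ is a scalar multiple of $f$, the element $p=yy^*/\|y\|^2$ is a projection. It belongs to $zD_1$. As $qv=v$ and $\|v\|=1$, we have
$$\|(1-q)p\|=\frac{\|(1-q)y\|}{\|y\|}\le\frac{\|y-v\|}{1-\|y-v\|}<\varepsilon$$
if $\delta$ was chosen small enough.
\end{proof}

We associate the algebras $M_n$, $\cl K^+$ and $M_{2^\infty}$ with the types ${\rm I}_n$, ${\rm I}_\infty$ and $\rm III$ respectively. Here ${\rm I}_\infty$ means homogeneous of degree $\aleph_0$.

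\begin{prop}\label{model}
Suppose that $\cl M$ is of type ${\rm I}_n$, ${\rm I}_\infty$ or $\rm III$, and let $F$ be the associated algebra. If $\cl M$ is a factor, then $\cl M\cong\ov F$. If $Z$ has no minimal projection, then $\cl M\cong\ov{C(\Delta)\otimes F}$.
\end{prop}

\begin{proof}
In the first case, $C=\bb C$. In the second case, $C$ is generated by countably many projections and has no minimal projection, so $C\cong C(\Delta)$. By Theorem \ref{criterion}, it suffices to find a copy $B$ of $C\otimes F$ in $\cl M$ with the following property: for all $j$ and $\varepsilon>0$, there is a nonzero projection $p\in B$ with $\|q_jp-p\|<\varepsilon$.

Suppose that $\cl M$ is of type III. Starting from $D=\bb C$, we apply Lemma \ref{step} to the pairs $(q_j,1/k)$ one after another. The increasing sequence of matrix algebras generates a copy $F$ of $M_{2^\infty}$. Since $C$ is central, $B=C^*(C,F)$ is isomorphic to $C\otimes F$, and it has the required property.

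Suppose that $\cl M$ is of type I. Let $(e_{ik})$ be matrix units with $\sum_ie_{ii}=1$ and $e_{11}$ abelian. Then $e_{11}\cl Me_{11}=Ze_{11}\cong Z$. Together with $C$, they generate a copy $B$ of $C\otimes F$. Given $j$, take a partial isometry $v$ with $vv^*\le q_j$ and $v^*v=ze_{11}$, where $z$ is a nonzero central projection. We write $e_{1i}v=z_ie_{11}$ with $z_i\in Z$, and we put
$$v_m=\sum_{i\le m}e_{ii}v=\sum_{i\le m}z_ie_{i1}.$$
The elements $(v-v_m)^*(v-v_m)\in Ze_{11}$ decrease to zero in order. Hence, for $\delta>0$, there are $m$ and a nonzero central projection $z'\le z$ with $\|(v-v_m)z'\|<\delta$. Shrinking $z'$, we may assume that $z'\in C$ and that $\|(z_i-\lambda_i)z'\|<\delta/m$ for some scalars $\lambda_1,\dots,\lambda_m$. Then $y=\sum_{i\le m}\lambda_iz'e_{i1}$ belongs to $B$ and $\|y-vz'\|<2\delta$. For small $\delta$, the projection $yy^*/\|y\|^2$ is as required.
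\end{proof}

To see that these models are distinct, we relate the type of $\ov A$ to $A$. Statements of this kind are known \cite{H3,AF}, and they follow quickly from section 3.

\begin{lem}\label{abelian}
Let $A$ be separable. If $a\in A_+$ is abelian, then $a\ov Aa$ is commutative. Moreover, $A$ is antiliminal if and only if $\ov A$ is of type $\rm III$.
\end{lem}

\begin{proof}
By Theorem \ref{criterion}, each $axa$ with $x\in\ov A_{sa}$ is the supremum of an increasing sequence in $aAa$. Hence $a\ov Aa$ commutes with $aAa$, and then with itself. If $a\neq0$, a suitable spectral projection of $a$ is therefore a nonzero abelian projection.

Conversely, let $e\in\ov A$ be a nonzero abelian projection. Choose $a\in P(A)$ with $\|ea-a\|<1/2$, and let $f$ be the range projection of $d=(a-\frac12)_+$. Then $\|(1-e)f\|<1$, so $f\precsim e$. Thus $d$ is a nonzero abelian element of $A$. The last assertion now follows from Proposition \ref{noII}.
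\end{proof}

\begin{lem}\label{blocks}
Let $B=C(X)\otimes F$, where $X$ is a point or $\Delta$ and $F$ is $M_n$, $\cl K^+$ or $M_{2^\infty}$. Then $\ov B$ and $I(B)$ have the type associated with $F$. They are factors if $X$ is a point, and they have no minimal central projection if $X=\Delta$.
\end{lem}

\begin{proof}
If $X$ is a point, then $B$ is prime, and both algebras are factors by (E1). If $X=\Delta$, every nonzero central summand contains a nonzero element of $B$ by (E1). This element is nonzero over two disjoint clopen sets, and $C(\Delta)$ is central by (E2). So the summand is not minimal.

Let $F$ be $M_n$ or $\cl K^+$. By Lemma \ref{abelian}, $e_{11}$ is abelian in $\ov B$. The projection $1-\sum_ie_{ii}\in\ov B$ is central by (E2), and it is then zero by (E1). Thus $\ov B$ has the stated type. In particular it is injective, so $I(B)=\ov B$.

If $F=M_{2^\infty}$, then $\ov B$ is of type III by Lemma \ref{abelian}. Let $J$ be the closed ideal generated by the finite projections of $I(B)=I(\ov B)$. Every projection in $J$ is finite. If $J\ne0$, then (E1) shows that $J\cap\ov B$ contains a nonzero projection, which is impossible. So $I(B)$ is of type III.
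\end{proof}

\begin{thm}\label{main}
Let $\cl S$ be a separable operator system and $A=C^*_e(\cl S)$. Let $F$ run through $M_1,M_2,\dots,\cl K^+,M_{2^\infty}$. There are $k_F\in\{0,1,\dots,\aleph_0\}$ and $l_F\in\{0,1\}$ such that
$$I(\cl S)\cong\prod_F\Big(I(F)^{k_F}\times I(C(\Delta)\otimes F)^{l_F}\Big)$$
and
$$\ov A\cong\prod_F\Big((\ov F)^{k_F}\times\big(\ov{C(\Delta)\otimes F}\big)^{l_F}\Big).$$
The numbers $k_F$ and $l_F$ are determined by the isomorphism class of either algebra. Every choice of them, not all zero, occurs for a separable AF algebra. In particular, $I(\cl S)$ is the injective envelope of a separable AF algebra.
\end{thm}

\begin{proof}
The algebra $\ov A$ has a faithful state and, by Proposition \ref{noII}, no summand of type II. So it is the product of summands of the types ${\rm I}_n$, ${\rm I}_\infty$ and III. Each of these is a product of countably many factors and of at most one algebra whose center has no minimal projection. Proposition \ref{model} gives the second formula. The first one follows from $I(\cl S)=I(\ov A)$ and \eqref{product}.

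By Lemma \ref{blocks}, in either algebra $k_F$ is the number of minimal central projections in the summand of the type associated with $F$. We have $l_F=0$ exactly when these projections add up to the unit of that summand. Finally, by \eqref{product}, any choice is realized by the direct sum of the corresponding algebras $F$ and $C(\Delta)\otimes F$, unitized if necessary.
\end{proof}

\begin{cor}\label{unique}
If $A$ is a separable prime antiliminal $C^*$-algebra, then
$$\ov A\cong\ov{M_{2^\infty}}\qquad\text{and}\qquad I(A)\cong I(M_{2^\infty}).$$
The only factors which are injective envelopes of separable operator systems are $M_n$, $B(\ell^2)$ and $I(M_{2^\infty})$.
\end{cor}

\begin{proof}
By (E1) and Lemma \ref{abelian}, $\ov A$ is a factor of type III, so Proposition \ref{model} applies. The second assertion follows from Theorem \ref{main}.
\end{proof}

The corollary applies to every separable simple infinite dimensional unital $C^*$-algebra. It applies to $C^*_r(G)$ for every countably infinite ICC group $G$, because this algebra is weakly dense in a ${\rm II}_1$ factor. It also applies to $C^*(\bb F_n)$ for $n\ge2$, which is primitive and has no nontrivial projection \cite{Ch}. Hence it applies to the finite dimensional operator system spanned by the unit, the generators of $C^*(\bb F_n)$ and their adjoints. Separability cannot be omitted, since the hyperfinite ${\rm II}_1$ factor is simple and injective.

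\section{Nuclear algebras inside injective envelopes}

Theorem \ref{main} shows that $I(A)$ is the envelope of a nuclear subalgebra, but that subalgebra need not contain $A$. To obtain a nuclear algebra containing $A$, we start from an arbitrary embedding into a purely infinite algebra and perturb it until it peaks.

Recall that a unital simple purely infinite $C^*$-algebra has real rank zero, and that each of its projections is subequivalent to every nonzero projection \cite{R}. The following lemma uses a slow rotation along a quasicentral approximate unit \cite{Ar}. Approximately central unitaries are used for a similar purpose in \cite{KOS}.

\begin{lem}\label{rotation}
Let $A\subset B$ be $C^*$-algebras and $\varphi$ a state on $A$. Let $p_n$ and $q_n$ be equivalent projections in $B$ such that, for all $x\in A$,
$$\|p_nxp_n-\varphi(x)p_n\|\to0,\qquad\|q_nxq_n-\varphi(x)q_n\|\to0,\qquad\|q_nxp_n\|\to0.$$
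Let $G\subset A$ be finite and $\varepsilon>0$. For all large $n$, there is a unitary $u\in B$ with $\|up_nu^*-q_n\|<\varepsilon$ and $\|uxu^*-x\|<\varepsilon$ for $x\in G$.
\end{lem}

\begin{proof}
We work in $B_\infty=\ell^\infty(B)/c_0(B)$. Let $v_1=p$ be the class of $(p_n)$, and let $v_2$ be the class of a sequence of partial isometries from $p_n$ to $q_n$. The hypothesis says that
$$v_i^*xv_j=\delta_{ij}\varphi(x)p,\qquad x\in A.$$
Let $(\rho,H,\xi)$ be the GNS triple of $\varphi$. The formula $V(\rho(x)\xi\otimes e_i)=xv_i$ defines a linear map $V:H\otimes\bb C^2\to B_\infty p$ with $V(\eta)^*V(\zeta)=\langle\zeta,\eta\rangle p$. Hence $\theta(\zeta\eta^*)=V(\zeta)V(\eta)^*$ defines a $*$-homomorphism $\theta$ from the compact operators on $H\otimes\bb C^2$ into $B_\infty$. It satisfies
$$x\theta(k)=\theta((\rho(x)\otimes1)k)\qquad\text{and}\qquad\theta(k)V(\zeta)=V(k\zeta).$$

Let $f$ be the projection of $\bb C^2$ onto the span of $e_1-e_2$, so that $(1-2f)e_1=e_2$. For a compact positive contraction $h$ on $H$, put
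$$u=\exp(i\pi\theta(h\otimes f))=1+\theta((e^{i\pi h}-1)\otimes f).$$
Then we have
$$\|ux-xu\|\le\pi\|h\rho(x)-\rho(x)h\|\qquad\text{and}\qquad\|uv_1-v_2\|\le\pi\|h\xi-\xi\|.$$
Taking $h$ from a quasicentral approximate unit, we make these quantities as small as we wish for $x\in G$. Being an exponential, $u$ lifts to a sequence of unitaries in $B$, and the conclusion follows.
\end{proof}

\begin{prop}\label{move}
Let $A$ be a separable prime antiliminal subalgebra of a simple purely infinite $C^*$-algebra $B$. Let $q\in B$ be a nonzero projection, $G\subset A$ a finite set and $\varepsilon>0$. Then there are a unitary $u\in B$ and $a\in P(A)$ such that
$$\|quau^*-uau^*\|<\varepsilon\qquad\text{and}\qquad\|uxu^*-x\|<\varepsilon\quad(x\in G).$$
\end{prop}

\begin{proof}
Choose a pure state $\psi$ on $B$ with $\psi(q)=1$, and put $\varphi=\psi|_A$. We represent $A$ faithfully and irreducibly, with no nonzero compact operator in the image. By Glimm's lemma \cite[Lemma 1.4.11]{BO}, $\varphi$ is the weak$^*$ limit of the vector states $\varphi_n$ given by an orthonormal sequence. These states are pure, and their support projections $s_n\in A^{**}$ are mutually orthogonal. Hence $\varphi(xs_nx^*)\to0$ for every $x\in A$.

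Let $(G_n)$ be an increasing sequence of finite sets with dense union in the unit ball of $A$. Excising $\varphi_n$, we find $a_n\in P(A)$ such that, for $x\in G_n$,
$$\|a_nxa_n-\varphi_n(x)a_n^2\|<\frac1n\qquad\text{and}\qquad\varphi(xa_n^2x^*)<\varphi(xs_nx^*)+\frac1n.$$
Put $b_n=(na_n-n+1)_+\in P(A)$. By real rank zero, the hereditary subalgebra of $B$ generated by $b_n$ contains a projection $p_n$ with $\|p_nb_n-b_n\|<1/n$. Since $\|a_np_n-p_n\|\le1/n$, we have $\|p_nxp_n-\varphi(x)p_n\|\to0$ for all $x\in A$.

Next, we excise the pure state $\psi|_{qBq}$ and use real rank zero again. This gives a nonzero projection $q_n'\le q$ with
$$\|q_n'yq_n'-\psi(y)q_n'\|<1/n,\qquad y\in G_n\cup\{xa_n^2x^*:x\in G_n\}.$$
It follows that $\|q_n'xa_n\|\to0$, and so $\|q_n'xp_n\|\to0$, for all $x\in A$. Choose $q_n\le q_n'$ equivalent to $p_n$. Then Lemma \ref{rotation} applies. By \eqref{trans}, the unitary $u$ which it provides satisfies
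$$\|qub_nu^*-ub_nu^*\|\le\|up_nu^*-q_n\|+2/n.$$
So we may take $a=b_n$ for a large $n$.
\end{proof}

\begin{thm}\label{generic}
Let $B_0$ be a separable simple purely infinite $C^*$-algebra, $X$ a totally disconnected compact metrizable space and $B=C(X,B_0)$. Suppose that $C(X)\subset A\subset B$, and that $A(t)=\{a(t):a\in A\}$ is prime and antiliminal for a dense set of $t\in X$. Let $\Omega$ be the point-norm closure of the set of embeddings ${\rm Ad}\,u|_A$, where $u\in B$ is unitary. Then the embeddings $\iota\in\Omega$ such that $\iota(A)$ peaks in $B$ form a dense $G_\delta$ subset of $\Omega$.
\end{thm}

\begin{proof}
The space $\Omega$ is completely metrizable. For a nonzero projection $q\in B$ and $\varepsilon>0$, consider the open set
$$\Omega(q,\varepsilon)=\{\iota\in\Omega:\|q\iota(a)-\iota(a)\|<\varepsilon\text{ for some }a\in P(A)\}.$$
Since $B$ is separable and has real rank zero, a countable set of projections peaks in $B$. By \eqref{trans} and Baire's theorem, it suffices to prove that each $\Omega(q,\varepsilon)$ is dense.

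Let $\iota\in\Omega$, let $G\subset A$ be finite and let $0<\delta<\varepsilon$. The map $\iota$ fixes $C(X)$ and preserves the norm at each point. So we can choose $t$ such that $q(t)\neq0$ and $\iota(A)(t)$ is prime and antiliminal. We apply Proposition \ref{move} to $\iota(A)(t)\subset B_0$, $q(t)$, $\iota(G)(t)$ and $\delta$. We obtain a unitary $u_0\in B_0$ and a positive element of norm one, which we write as $\iota(a)(t)$ with $a\in P(A)$.

The resulting strict inequalities persist on a clopen neighborhood $U$ of $t$. Let $u$ be equal to $u_0$ on $U$ and to $1$ elsewhere. Then ${\rm Ad}\,u\circ\iota$ is within $\delta$ of $\iota$ on $G$, and the element $a1_U\in P(A)$ shows that it belongs to $\Omega(q,\varepsilon)$.
\end{proof}

The next lemma puts an arbitrary antiliminal algebra into the form required above.

\begin{lem}\label{field}
Let $A$ be separable and antiliminal. There is a central subalgebra $C(X)\subset\ov A$, with $X$ totally disconnected and metrizable, such that $A_1=C^*(A,C(X))$ is a continuous field over $X$ whose fibers over a dense set are prime and antiliminal.
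\end{lem}

\begin{proof}
For $a\in\ov A$, let $\nu(a)$ be the least central element dominating $|a|$. It satisfies $\|az\|=\|\nu(a)z\|$ for every central projection $z$, and hence $\|\nu(a)-\nu(b)\|\le\|a-b\|$. By a countable iteration, we find a central subalgebra $C(X)$, generated by countably many projections, such that $\nu(A_1)\subset C(X)$. The norm of $a\in A_1$ in the fiber at $t$ is
$$\|a(t)\|=\inf\{\|a1_U\|:U\ni t\text{ clopen}\}=\nu(a)(t).$$
So the field is continuous. By Theorem \ref{criterion}, we have $\ov{A_1}=\ov A$. Therefore $A_1$ is antiliminal by Lemma \ref{abelian}.

Let $\cl D$ be the set of elements $(a-\frac12)_+$, where $a$ runs through a countable dense subset of $(A_1)_+$. If $b$ is a positive element of norm one in the fiber at $t$, then there is $d\in\cl D$ with $0\ne d(t)=r^*br$ for some $r$ in that fiber. Thus, if the fiber at $t$ is not prime or not antiliminal, then $t$ belongs to one of the countably many sets
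\begin{align*}
Y(d,d')&=\{t:d(t)\ne0,\ d'(t)\ne0,\ (dA_1d')(t)=0\},\\
Y(d)&=\{t:d(t)\text{ is nonzero and abelian}\},
\end{align*}
where $d,d'\in\cl D$. Each of these sets is relatively closed in an open set. By Baire's theorem, it suffices to show that none of them contains a nonempty clopen set $U$.

If $U\subset Y(d)$, then $d1_U$ is a nonzero abelian element of $A_1$, which is impossible. Suppose that $U\subset Y(d,d')$. Let $z\in\ov A$ be the supremum of the range projections of the elements of $A_1d1_U$. It commutes with the unitaries of $A_1$, so it is central by (E2). We have $d'z=0$ and $d1_U(1-z)=0$. Since $\nu(d)$ and $\nu(d')$ are bounded away from zero on $U$, we get $1_Uz=0=1_U(1-z)$. This is a contradiction.
\end{proof}

\begin{thm}\label{ozawa}
Let $A$ be a separable exact $C^*$-algebra which is antiliminal or prime. Then there is a separable nuclear $C^*$-algebra $N$ such that
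$$A\subset N\subset\ov A\subset I(A).$$
If $A$ is antiliminal, we can take $N\cong C(X)\otimes\cl O_2$ with $X$ totally disconnected. If $A$ is both antiliminal and prime, we can take $N\cong\cl O_2$.
\end{thm}

\begin{proof}
Suppose that $A$ is antiliminal, and take $X$ and $A_1$ as in Lemma \ref{field}. If $A$ is also prime, then $\ov A$ is a factor and $X$ is a point. The algebra $A_1$ is a quotient of $A\otimes C(X)$, so it is exact \cite[Chapter 9]{BO}.

A separable unital exact $C^*$-algebra which is a continuous field over a compact metrizable space $X$ has a unital $C(X)$-linear embedding into $B=C(X)\otimes\cl O_2$ \cite[Appendix]{Bl}. When $X$ is a point, this is Kirchberg's embedding theorem \cite{KP}. Such an embedding is isometric on each fiber. By Theorem \ref{generic}, we may therefore assume that $A_1$ peaks in $B$. Corollary \ref{same} gives
$$A\subset A_1\subset B\subset\ov{A_1}=\ov A.$$

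Suppose now that $A$ is prime and not antiliminal. We may assume that $A$ is not a matrix algebra, so that $\cl K\subset A\subset B(\ell^2)$. Since $A$ peaks in $B(\ell^2)$, we have $\ov A=B(\ell^2)$. Let $\tau$ be the inclusion of the exact algebra $Q=A/\cl K$ into the Calkin algebra. As $A$ is locally reflexive and $\cl K$ is nuclear, $\tau$ has a completely positive lifting \cite{EH,BO}. So it defines a class $[\tau]\in KK^1(Q,\bb C)$.

Let $D$ be the unital Kirchberg algebra satisfying the UCT with $K_0(D)=0$ and $K_1(D)=\bb Z$ \cite{R}. It is $KK$-equivalent to $C_0(\bb R)$. Hence there is a unital embedding $\sigma$ of $D$ into the Calkin algebra whose class in $KK^1(D,\bb C)$ is invertible.

By Kirchberg's existence theorem \cite[Theorem A]{Ga}, a class in $KK(Q,D)$ is represented by a unital embedding provided that it takes $[1_Q]$ to $[1_D]$. This condition is vacuous here. Thus there is a unital embedding $\theta:Q\to D$ with $[\sigma\circ\theta]=[\tau]$.

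By Voiculescu's theorem, two unital embeddings into the Calkin algebra with the same class in $\rm Ext$ are conjugate by a unitary of the Calkin algebra \cite[Section 15]{B}. Hence $\tau(Q)\subset w\sigma(D)w^*$ for such a unitary $w$. The preimage $N$ of $w\sigma(D)w^*$ in $B(\ell^2)$ contains $A$. It is nuclear, being an extension of $D$ by $\cl K$.
\end{proof}

The case left open includes the algebras with $\bigoplus_nM_{k_n}\subset A\subset\prod_nM_{k_n}$. There the conjecture would imply that every separable exact quasidiagonal $C^*$-algebra embeds into a nuclear quasidiagonal one. Our method does not address that embedding problem.

\end{document}
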